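\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\E{\mathbb E}\def\eps{\varepsilon}\def\K{\mathcal K}
\def\val{\operatorname{val}}
\title{Optimal Biclique Partitions and Semi-Algebraic Off-line Range Searching in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to subpolynomial factors, the worst-case size of a biclique partition of the containment graph between $m$ points in $\R^d$ and $n$ semi-algebraic ranges of constant complexity with $s$ degrees of freedom. The result covers all constants $d,s$, all $m,n$, and arbitrary real inputs. A partition of this size can be computed deterministically within the same time bound, which therefore also holds for off-line range searching and point enclosure over any semigroup.

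In the plane the bound is
$O^*\bigl(m+n+\sum_{j=2}^s m^{2/(j+1)}n^{1-2/(j(j+1))}\bigr)$.
This improves the bound of Agarwal, Ezra, and Sharir for every $s\ge3$. In $\R^d$, for $m=n$, the bound is $O^*(n^{2d/(d+1)})$ however large $s$ is.
\end{abstract}

\section{Introduction}

In off-line range searching we are given the points and all the query ranges in advance, and we want the total weight of the points in each range. For $m$ points and $n$ simplices in $\R^d$ this takes $O^*((mn)^{d/(d+1)}+m+n)$ time.\footnote{The notation $O^*(\cdot)$ hides a factor $C_\eps(m+n)^\eps$, for any $\eps>0$. Logarithms are to base 2. Algorithms run on a real RAM.} For curved ranges, the known bounds deteriorate as the number of parameters of a range grows. This paper determines how much of that deterioration is necessary for algorithms that decompose the containment graph into bicliques.

\paragraph{Problem statement.}
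Fix a Boolean combination $\Phi$ of sign conditions on $O(1)$ polynomials on $\R^d\times\R^s$, each of degree at most a constant $\Delta\ge1$. We identify a range with its parameter vector $\sigma\in\R^s$; it contains $p\in\R^d$ when $\Phi$ holds. For a set $P$ of $m$ points and a set $\Sigma$ of $n$ ranges, $\Sigma\mathop\Phi P$ denotes the set of containment pairs. A \emph{biclique partition} expresses this set as a disjoint union of products $\Sigma_i\times P_i$, and its \emph{size} is $\sum_i(|\Sigma_i|+|P_i|)$. In a \emph{biclique cover} the products may overlap.

The problem is symmetric in $(m,d)$ and $(n,s)$, and it has a standard near-linear solution if $d=1$ or $s=1$. We therefore assume $2\le d\le s$.

\paragraph{Related work.}
Polynomial partitioning gives partitions of size
$O^*(m^{s/\kappa}n^{1-1/\kappa}+m+n)$ with $\kappa=(ds-1)/(d-1)$~\cite{AAEKS,Do}. The same exponents appear in the semi-algebraic Zarankiewicz problem~\cite{FPSSZ,TY}. In the plane, Agarwal, Ezra, and Sharir~\cite{AES} obtained size and expected time
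\[
O^*\bigl(m^{\frac{2s}{5s-4}}n^{\frac{5s-6}{5s-4}}+m^{2/3}n^{2/3}+m+n\bigr),
\]
matching the incidence bound of Sharir and Zahl~\cite{SZ}; see also Chan, Cheng, and Zheng~\cite{CCZ}. They asked whether the general bound can also be improved in $\R^3$. These planar results rest on cutting curves into pseudo-segments. Chan and Zheng~\cite{CZ} recently reduced the number of cuts to $O^*(n^{13/9})$ for circles and parabolas. This gives $O^*(n^{61/45})$ incidences between $n$ points and $n$ circles, and better stabbing structures. For uniformly random points, Afshani and Cheng~\cite{AC} improved the general trade-off by approximating the range boundaries locally.

\paragraph{Our results.}
List the monomials in $d-1$ variables by increasing degree, and let $0=\delta_1\le\delta_2\le\cdots$ be their degrees. Put
\[
\kappa_j=j+\frac{\delta_1+\dots+\delta_j}{d-1},\qquad
W(m,n)=m+n+\sum_{j=d}^s m^{j/\kappa_j}\,n^{1-1/\kappa_j}.
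\]

\begin{theorem}\label{thm:main}
A biclique partition of $\Sigma\mathop\Phi P$ of size $O^*(W(m,n))$ can be computed deterministically in $O^*(W(m,n))$ time.
\end{theorem}

\begin{theorem}\label{thm:lower}
For all $m,n$ there is an instance, with a predicate of complexity bounded in terms of $d$ and $s$, for which every biclique cover has size $\Omega(W(m,n)/\log(2mn))$.
\end{theorem}

For $d=2$ we have $\kappa_j=j(j+1)/2$, so the terms of the sum are
\[
m^{2/3}n^{2/3},\quad m^{1/2}n^{5/6},\quad m^{2/5}n^{9/10},\quad\dots
\]
For every $s\ge3$ this is a polynomial improvement on~\cite{AES} whenever $m=n^a$ with $1/s<a<5/4$. Outside that interval the earlier bound was already optimal. For $d=3$ the terms are $m^{3/4}n^{3/4}$, $m^{2/3}n^{5/6}$, $m^{5/8}n^{7/8},\dots$, which answers the question about $\R^3$. In every dimension, $W(m,n)=O((mn)^{d/(d+1)}+m)$ for $n\le m$. Summing over the bicliques gives the following.

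\begin{corollary}
Off-line range searching and point enclosure, with weights in any semigroup, take $O^*(W(m,n))$ time. If $\Sigma\mathop\Phi P$ contains no $K_{u,u}$, it has $O^*(u\,W(m,n))$ edges.
\end{corollary}

The exponents come from Taylor approximation. Replacing a boundary by its Taylor polynomial misclassifies only pairs in a thin slab. This is efficient if a slab of width $\delta$ holds about a $\delta$ fraction of the pairs, which arbitrary inputs need not satisfy. We show that a minimal counterexample, suitably magnified, does satisfy it.

Section~\ref{sec:one} gives a criterion for values to spread evenly along a line. Section~\ref{sec:two} describes minimal counterexamples. Section~\ref{sec:three} combines the two to find large bicliques, and Section~\ref{sec:alg} turns this into an algorithm. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

The mechanism in Section~\ref{sec:one} finds a product structure by pigeonholing over scales and deduces translation invariance from it. It is modeled on the projection theorems of Orponen~\cite{Or} and Wu~\cite{Wu} and on the high-entropy method of Einsiedler and Katok~\cite{EK}. We combine scales as in the local entropy averages of Hochman and Shmerkin~\cite{HS}. Changing basis to obtain a large margin goes back to Forster~\cite{Fo}. We use these ideas but none of these theorems.

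\section{Spreading Values Along a Line: The First Step}\label{sec:one}

In this section, a \emph{form} is a linear form on a real vector space of dimension at most $N$. The number $\eps>0$ is smaller than a suitable absolute constant, and the constants in $O(\eps)$ are absolute.

\subsection{The setup}

A set $\tau$ is \emph{$\eta$-flat} for a form $h$ if $|h(x)-h(x')|\le\eta|h(x)|$ for all $x,x'\in\tau$. Let $x$ be a random vector and $f$ a random form, not necessarily independent. An \emph{$\eta$-flat hierarchy of depth $J$} is a refining sequence of finite partitions $\Xi_0,\dots,\Xi_J$ of a set containing $x$ almost surely, with $\Xi_0$ trivial, such that for $j<J$
\begin{equation}\label{eq:flat}
\E\,\sup_h\Pr\bigl[\Xi_{j+1}(x)\text{ is not $\eta$-flat for }h\ \big|\ f,\Xi_j(x)\bigr]\le\eta .
\end{equation}
Here $\Xi_j(x)$ is the cell containing $x$. Write $\tau=\Xi_J(x)$, and fix a point, called the \emph{center}, in each cell of $\Xi_J$.

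The \emph{class} $Z=Z(f)$ is the vector of conditional probabilities, given $f$, of the cells of $\Xi_J$, rounded down to multiples of $\eps/(2|\Xi_J|)$. With probability at least $1-\eps$,
\begin{equation}\label{eq:dens}
\Pr[\tau\mid f]\le2\Pr[\tau\mid Z].
\end{equation}
Let $\nu_Z$ be the law of $f$ given $Z$. By convexity, \eqref{eq:flat} also holds with $Z$ in place of $f$.

A \emph{partner} is a random form $g$ such that $Z(g)=Z(f)$ and $(x,f,g)$ has the same law as $(x,g,f)$. A \emph{gauge} assigns to each value of $(Z,\tau)$ a seminorm $\|h\|=\max_a|h(x_a)|$, where the $x_a$ are centers and $x_1$ is the center of $\tau$. It is \emph{valid} at $(Z,\tau)$ if $|h|\le2\|h\|$ on $\tau$ for every $h$.

Let $g_1,\dots,g_q$ be partners, and put $h_i=f-g_i$. They are \emph{$(M,H)$-separated} if for every gauge there is a random set $U\subseteq\{1,\dots,q\}$ with $\E[(q-|U|)\mathbf 1_{\rm valid}]\le\eps q$, such that for each $i\in U$:
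\begin{description}
\item[(S1)] $\|h_i\|>0$ and $|h_i(x)|\le\|h_i\|/4$;
\item[(S2)] $\|h_{i'}\|\le2^{-M}\|h_i\|$ for all $i'>i$ in $U$;
\item[(S3)] $\nu_Z\{f':\|f'-f\|\le\|h_i\|\}\ge2^{-H}$.
\end{description}
Informally, the next lemma says that each such partner forces the values of $f$ to be uniformly spread over $M$ consecutive scales.

\begin{lemma}\label{lem:key}
Given $N,\eps$ there is an integer $w$, and for every integer $M\ge1$ there are $J,\eta,q_0$, with the following property. Suppose we have an $\eta$-flat hierarchy of depth $J$ and $q\ge q_0$ partners that are $(M,H)$-separated, with $H\le2NqM$. Then:

{\rm(a)} $qM\le8w(H+1)$.

{\rm(b)} Suppose also that $2^{-T}\le\|h_i\|\le1$ for $i\in U$, where $T$ is an integer with $T+M\le2qM$. Then there are a value of $(Z,\tau)$ of positive probability and a set $B$ of forms such that $\Pr[f\in B\mid Z,\tau]\ge\eps/3$ and
\[
\Pr\bigl[f\in B,\ |f(x')-y|\le2^{-T}\bigr]\le2^{-(1-O(\eps))qM}
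\qquad\text{for all }x'\in\tau,\ y\in\R .
\]
\end{lemma}

The rest of the section proves the lemma. Put $b=\lceil N/\eps\rceil$, and choose $R=2^w$ with $R^\eps\ge100b/\eps$. Given $M$, choose, in this order, a large integer $r$, a small $\zeta$, a small $\xi$, a large $J$, a small $\eta$, and a large $q_0$.

\subsection{A random tree of cells}

Take the complete $b$-ary tree of depth $J$, and give each vertex of depth $j$ a cell of $\Xi_j$. The cells of its children are drawn independently from the law of $\Xi_{j+1}(x)$, conditioned on $Z$ and on the parent's cell. Each leaf carries the center of its cell.

We use two couplings. Under the \emph{true law}, the leftmost branch carries the cells of $x$, and the rest of the tree is independent of all other variables given $(Z,\tau)$. Under the \emph{product law}, the tree is independent of $f$ given $Z$. On the event \eqref{eq:dens}, the true law of $f$ and the tree is at most twice the product law.

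Choose $j\in\{0,\dots,J-1\}$ uniformly. Let $\tau_1,\dots,\tau_b$ be the cells of the children of the leftmost vertex of depth $j$. Let $x_a$ be the center at the leftmost leaf below the $a$th child. Performing this construction separately for each $(Z,\tau)$ defines a random gauge; we use its set $U$.

We claim that, with probability at least $1-2\eps$,
\begin{equation}\label{eq:dom}
|h(x')-h(x_1)|\le N\eta\|h\|\qquad\text{for all $h$ and all }x'\in\tau_1 .
\end{equation}
Among $x_1,\dots,x_b$ choose a basis of their span of maximum volume, breaking ties at random. With probability at least $1-N/b$ the index $1$ is not chosen. By Cramer's rule, the coordinates of $x_1$ in this basis are at most $1$ in absolute value.

Now complete each independent subset of $x_2,\dots,x_b$ to a basis of the whole space. Given $Z$ and the parent's cell, the dual forms are independent of $\tau_1$. So $\tau_1$ is $\eta$-flat for all of them with probability at least $1-2^bN\eta$. For the chosen subset, the forms dual to the added vectors vanish at $x_1$, and hence on $\tau_1$. Expanding $h$ in the dual basis gives \eqref{eq:dom}. In particular, the gauge is then valid.

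\subsection{Most scales are regular}

For each leaf, and for each ordered pair of leaves, take an independent random system of nested dyadic intervals, with a uniform shift at every length. We use the first kind to round the value of $f$ at a leaf, and the second to round the difference of its values at two leaves. For $t\in\mathbb Z$, define these functions of $f$:
\begin{itemize}
\item $Y_t^a$ is the interval of length $2^{-t}$ containing $f(x_a)$.
\item $Q_t$ consists of $Y_t^1$ and the intervals of length $2^{-t}$ containing the differences $f(x_a)-f(x_1)$.
\item $G_l^a$ consists of the intervals of length $2^{-t-r}$ containing the differences for all pairs of leaves below the depth-$l$ ancestor of the leaf of $x_a$.
\item $G$ consists of $G_{j+1}^1,\dots,G_{j+1}^b$ and the rounded differences in $Q_t$.
\item $G^+=G_j^a$, which does not depend on $a$.
\end{itemize}
Thus $G^+$ determines $G$, and $G$ determines every $G_{j+1}^a$. Conditional laws of these variables are taken under $\nu_Z$, with the tree and the shifts fixed.

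Fix $a$, and put $\iota_t=-\log\nu_Z(Y_t^a)$. Call $t$ \emph{live} for $a$ if $\iota_t\le H$. Since $\iota_t$ is nonnegative and nondecreasing, telescoping in each residue class modulo $l$ gives
\begin{equation}\label{eq:tel}
\sum_{t\text{ live}}\min(z,\iota_{t+l}-\iota_t)\le l(H+z)\qquad(l\ge1,\ z>0).
\end{equation}
Call $t$ \emph{irregular} for $f$ if, for some $a$ for which it is live, one of the following holds:
\begin{description}
\item[(I1)] the laws of $Y^a_{t+r}$ given $(Y_t^a,G)$ and given $(Y_t^a,G^+)$ are more than $\xi$ apart in $\ell_1$;
\item[(I2)] $\nu_Z(Y^a_{t+w}\mid Y_t^a,G^+)<\zeta^2$.
\end{description}
We show that under the product law the expected number of irregular scales is at most $\eps qM$. By the symmetry of the tree, it suffices to treat $a=1$ and multiply by $b$.

For (I1), let $v_l$ be the law of $Y^1_{t+r}$ given $(Y^1_t,G^1_l)$. The vectors $v_J,\dots,v_0$ form a martingale. Given $Y_t^1$, we therefore have
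\[
\sum_l\E\|v_l-v_{l+1}\|_2^2\le1-\|v_J\|_2^2
=\E\bigl[1-2^{\iota_t-\iota_{t+r}}\bigr]\le\E\min(1,\iota_{t+r}-\iota_t).
\]
The law given $G$ is an intermediate term of this martingale between $v_{j+1}$ and $v_j$. Since $j$ is uniform, \eqref{eq:tel} bounds the expected number of scales of type (I1) by $2^rr(H+1)/(J\xi^2)$.

For (I2), at most $w(H/\log(1/\zeta)+1)$ live scales have $\nu_Z(Y^1_{t+w}\mid Y^1_t)\le\zeta$, by \eqref{eq:tel}. For the others, fix $Y_t^1$ and consider a value of $Y^1_{t+w}$ of probability $p>\zeta$. It occurs together with (I2) with probability at most $\min(\zeta^2,2\zeta^2(1-p))$. Use the second bound for the most likely value, of probability $p_0$, and $\zeta^2\le\zeta p$ for the rest. The total is at most
\[
2\zeta(1-p_0)\le2\zeta\,\E\min(1,\iota_{t+w}-\iota_t).
\]
These scales thus contribute at most $2\zeta w(H+1)$. Since $H\le2NqM$, the choice of $\zeta,J,q_0$ gives the claimed bound.

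\subsection{Putting it all together}

Return to the true law. A \emph{slot} is a pair $(i,t)$ with $2^{-M}<2^{t+w}\|h_i\|\le1$. Every $i$ with $\|h_i\|>0$ has $M$ slots. By (S2), different indices in $U$ use different scales. Discard a slot if:
\begin{enumerate}
\item[(i)] \eqref{eq:dens} or \eqref{eq:dom} fails, or $i\notin U$;
\item[(ii)] one of $\tau_2,\dots,\tau_b$ is not $\eta$-flat for $h_i$;
\item[(iii)] $G(f)\ne G(g_i)$, or some $f(x_a)$ is within $2^{-t}R^{-\eps}$ of an endpoint of $Y_t^a$;
\item[(iv)] $t$ is irregular for $f$;
\item[(v)] $t$ is irregular for $g_i$.
\end{enumerate}
Applied in order, each rule loses $O(\eps)qM$ slots in expectation. For (ii), those cells are independent of $h_i$ given $Z$ and the parent's cell, so \eqref{eq:flat} applies. For (iii), flatness, \eqref{eq:dom}, and the random shifts bound the probability by $2N\eta2^rb^{2J}+2b/R+2bR^{-\eps}$. For (iv), use the preceding subsection and \eqref{eq:dens}. For (v), exchange $f$ and $g_i$: the expected number of slots irregular for $g_i$ equals the number irregular for $f$, and all of the latter were discarded by (i)--(iv). So $(1-O(\eps))qM$ slots survive in expectation.

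We claim that every surviving slot satisfies
\begin{equation}\label{eq:smooth}
\nu_Z(Y^1_{t+w}\mid Y^1_t,G)\le R^{2\eps-1}.
\end{equation}
Write $g=g_i$ and $h=h_i$, and take $2^{-t-w}$ as the unit of length. By (S1) and \eqref{eq:dom}, $|h(x_1)|\le\|h\|/2$. Choose $a$ with $|h(x_a)|=\|h\|$. The forms $f,g$ have the same $Y_t^1,Y_t^a,G$. By (S3) and (iii), $t$ is live for both $1$ and $a$.

Let $\alpha$ be the law of the value at $x_1$ given $(Y_t^1,G)$. Let $\alpha_f$ be its law given $(Y_t^1,G^+(f))$, and let $\beta_f$ be the law of the value at $x_a$ given $(Y_t^a,G^+(f))$. Put
\[
c_f=f(x_a)-f(x_1),\qquad
\gamma_f=\nu_Z(Y_t^a\mid G^+(f))/\nu_Z(Y_t^1\mid G^+(f)),
\]
and define the same objects for $g$. Let $S^{+k}$ be the interval $S$ extended by $k2^{w-r}$ at both ends. The variable $G^+$ fixes the difference of the two values up to $2^{w-r}$. So, for intervals $S$ within distance $\frac34R^{1-\eps}$ of $f(x_1)$,
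\[
\alpha_f(S)\le\gamma_f\beta_f(S^{+1}+c_f),\qquad
\gamma_f\beta_f(S+c_f)\le\alpha_f(S^{+1}),
\]
and likewise for $g$. As (I2) fails, both $\gamma_f$ and $\gamma_g$ lie in $[\zeta^2,\zeta^{-2}]$.

Suppose $\gamma_f\le\gamma_g$; otherwise exchange their roles in the next inequality. Pass through $\alpha,\alpha_f,\beta_f,\beta_g,\alpha_g,\alpha$, using these inequalities and the failure of (I1). This gives
\[
\alpha(S)\le\alpha(S^{+5}+c_f-c_g)+4\xi/\zeta^2,
\qquad 2^{-M-1}\le|c_f-c_g|\le3/2 .
\]
Start from $S=Y_{t+w}^1(f)$ and iterate until the displacement reaches $R^{1-\eps}/2$. This takes at most $2^{M+1}R$ steps. By the choice of $r$ and $\xi$, the accumulated extension is at most $1$ at each end, and the accumulated error is at most $1/R$. We obtain at least $R^{1-\eps}/10$ disjoint intervals, each of mass at least $\alpha(S)-1/R$. Hence $\alpha(S)\le11R^{\eps-1}$, which proves \eqref{eq:smooth}.

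\emph{Proof of {\rm(a)}.} Sum $1-\nu_Z(Y^1_{t+w}\mid Y^1_t,G)$ over the live scales. Under the product law, dropping $G$ can only increase the expectation, so \eqref{eq:tel} bounds it by $w(H+1)$. Each surviving slot contributes at least $1/2$. Thus $qM/4\le2w(H+1)$.

\emph{Proof of {\rm(b)}.} Surviving slots satisfy $-M<t+w\le T$, a range of at most $2qM$ scales. Call $t$ in this range \emph{light} if $\nu_Z(Y^1_{t+w}\mid Q_t)\le R^{3\eps-1}$. The pair $(Y_t^1,G)$ determines $Q_t$. Further conditioning lowers the probability of the observed value by a factor $R^\eps$ with probability at most $R^{-\eps}$. By \eqref{eq:smooth} and \eqref{eq:dens}, the expected number of light scales, counted only when \eqref{eq:dom} holds, is at least $(1-O(\eps))qM$.

Fix $Z,\tau,j$, a tree satisfying \eqref{eq:dom}, the shifts, and a residue class modulo $w$ in which the conditional expectation is at least $(1-O(\eps))qM/w$. The residue class has at most $3qM/w$ scales in the range. Let $B$ consist of the forms of class $Z$ whose number of light scales in it is at least this expectation minus $\eps qM/w$. Then $\Pr[f\in B\mid Z,\tau]\ge\eps/3$.

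Fix $x'\in\tau$ and $y$. By \eqref{eq:dom}, two forms in the slab $|f(x')-y|\le2^{-T}$ with the same $Q_t$ differ at $x_1$ by at most $2^{1-T}+N\eta2^{1-t}\le3\cdot2^{-t-w}$. Given $Q_t$, the slab therefore meets at most four values of $Y^1_{t+w}$. Since $Q_{t+w}$ refines $(Q_t,Y^1_{t+w})$, the forms in the slab that are light at $l$ prescribed scales of the residue class have mass at most $(4R^{3\eps-1})^l$. There are at most $2^{3qM/w}$ sets of scales, and $w\ge1/\eps$. This proves (b), and Lemma~\ref{lem:key}. \qed

\section{Cancellation in Critical Graphs: The Second Step}\label{sec:two}

We first record a consequence of the cutting lemma. The \emph{faces} of a finite set of linear forms are the classes of vectors with equal sign patterns. A form \emph{crosses} a set if its sign is not constant there.

\begin{lemma}\label{lem:cut}
For a finite multiset in $\R^N$ and $\eta>0$, there are $O(\eta^{-N})$ linear forms such that the faces crossed by any one linear form contain at most an $\eta$ fraction of the multiset. For constant $\eta$ they can be found deterministically in linear time.
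\end{lemma}
\begin{proof}
Each nonzero vector $v$ defines the dual hyperplane $\{h:h(v)=0\}$. By~\cite{Ch93}, a neighborhood of the origin in the dual space can be covered, within the stated time, by $O(\eta^{-N})$ simplices, each with its interior met by at most an $\eta$ fraction of these hyperplanes. Take their vertices. A positive multiple of any form $h$ is a convex combination of the vertices of one simplex. If the hyperplane of $v$ misses its interior, no two of these vertices have opposite signs at $v$. The sign of $h$ is then constant on the face of $v$.
\end{proof}

\subsection{Critical graphs and their limits}

Let $\theta\in(0,1)^2$ with $\theta_1+\theta_2>1$. We identify a bipartite graph with its edge set $E$. If it has $m(E)$ left and $n(E)$ right endpoints, put
\[
\val_\theta(E)=|E|\,m(E)^{-\theta_1}n(E)^{-\theta_2}.
\]
Call $E$ \emph{$\theta$-critical} if no subset has larger value.

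We take limits in an ultrapower ${}^*\R$; see~\cite{AFHL} for transfer, countable saturation, Loeb measure, and liftings. In this section and the next, graphs and functions on their vertices are internal unless stated otherwise. Write $u\lesssim v$ if $u\le Cv$ for a finite $C$, and $u\asymp v$ if this holds both ways. Write $u\ll v$ if $v>0$ and $u/v$ is infinitesimal.

Let $\pi,\mu,\nu$ be the Loeb measures of the uniform distributions on the edges, the left vertices, and the right vertices. A \emph{subgraph} is an internal edge set of positive measure. Every measurable edge set is, up to a null set, a countable union of subgraphs. We use one convention throughout: \emph{when we say that almost every edge has an associated constant, rectangle, or basis, all these objects come from one countable list.} Constants may be any elements of ${}^*\R$.

A graph is \emph{$\theta$-spread} if all its subsets have value $\lesssim\val_\theta(E)$. Then, for a finite $C$,
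\begin{equation}\label{eq:spread}
\pi(A\times B)\le C\mu(A)^{\theta_1}\nu(B)^{\theta_2}.
\end{equation}
Subgraphs of a spread graph are spread. By concavity, so is a \emph{blow-up}, in which each vertex on one side is replaced by the same number of copies. All graphs in the rest of this section are spread.

\begin{lemma}\label{lem:line}
For a scalar function $v$ on the right vertices, there is a countable set of constants with the following property. For every scalar function $u$ on the left vertices, almost every edge $(p,\sigma)$ has one of these constants in the closed interval between $u(p)$ and $v(\sigma)$. This remains true if $u$ is randomized.
\end{lemma}
\begin{proof}
Cut the line at the $r$-quantiles of $v$ under $\nu$. Let $\mu_i,\nu_i$ be the masses of the resulting open intervals under $u,v$, so $\nu_i\le1/r$. By \eqref{eq:spread} and H\"older's inequality, $u$ and $v$ lie in the same open interval with probability at most $C\sum_i\mu_i^{\theta_1}\nu_i^{\theta_2}\le Cr^{1-\theta_1-\theta_2}$. This bound is uniform in $u$. Use all finite $r$.
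\end{proof}

\subsection{Tame and wild labelings}

A \emph{labeling of rank $N$}, with $N$ finite, is a function $F(p,\sigma)=\langle\phi(p),\psi(\sigma)\rangle$ with labels $\phi(p),\psi(\sigma)\in{}^*\R^N$. A change of basis acts dually on the two labels.

A \emph{majorant} is a rectangle $A\times B$ with nonnegative functions $a,b$ such that $|F(p,\sigma)|\le a(p)b(\sigma)$ on the whole rectangle, including its non-edges. It is \emph{attained} at an edge of the rectangle if $ab\lesssim|F|$ there. Call $F$ \emph{tame} if almost every edge has a majorant attained at it. Call $F$ \emph{wild} if every majorant is attained only on a null set. We use the following facts.
\begin{itemize}
\item By exhaustion, a labeling that is not tame is wild on some subgraph.
\item Labelings of rank at most one are tame. Rescaling individual labels by nonzero scalars affects neither property. Both properties pass to subgraphs and blow-ups.
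\item Wildness is a countable conjunction of internal conditions: for each finite $k$, every majorant has $ab\le k|F|$ on at most a $1/k$ fraction of the edges.
\item Split a majorant according to whether $a$ or $b$ vanishes. On each part, either $F=0$ identically, or $a,b>0$ and some basis has $|\phi|\lesssim a$ and $|\psi|\lesssim b$. For the latter, take the symmetric convex hull of the vectors $\phi/a$, thicken it so that its pairings with all $\psi/b$ are at most $2$, and use its John ellipsoid.
\end{itemize}

\begin{lemma}\label{lem:sum}
Suppose $F=F'+F''$ is wild and $F',F''$ are tame. Then almost every edge has $|F|\ll|F'|\asymp|F''|$, and lies in a majorant of $F$ with $ab\lesssim|F'|$ at that edge.
\end{lemma}
\begin{proof}
Intersect majorants attained by $F'$ and $F''$. If neither function vanishes identically there, apply Lemma~\ref{lem:line} to $a'/a''$ and $b''/b'$. This gives a subrectangle on which one of $a'b',a''b''$ dominates the other. In all cases $F$ has a majorant with $ab\lesssim|F'|+|F''|$ at the edge. Wildness gives $|F|\ll ab$, and the claims follow.
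\end{proof}

In a fixed basis, let $\bar\phi,\bar\psi$ be the standard parts of $\phi/|\phi|$ and $\psi/|\psi|$.

\begin{lemma}\label{lem:wild}
Suppose that $|F|\ll|\phi||\psi|$ almost everywhere, and that $\bar\psi$ lies in each real hyperplane with probability zero. Then $F$ is wild.
\end{lemma}
\begin{proof}
Normalize the labels to unit length. Suppose a majorant is attained on a subgraph, and let $b_0$ be a median of $b$ there. Among the right vertices with $b\le b_0$ are $N$ with independent $\bar\psi$. Thus $a(p)b_0\gtrsim1$ for all $p\in A$. The edges with $b\ge b_0$ then have $|F|\gtrsim1$, a contradiction.
\end{proof}

\subsection{Minimal labelings}

A wild labeling is \emph{right-minimal} if every labeling of smaller rank whose left label is a linear image of $\phi$ is tame, also on every blow-up. The right label of that labeling is arbitrary. \emph{Left-minimal} is defined symmetrically.

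Let $F$ be minimal on at least one side. A nonzero linear form in $\phi$ or in $\psi$ vanishes only on a null set, since otherwise we could drop a coordinate on a subgraph. So, in any basis, we can rescale almost all labels to obtain the \emph{graph form}
\begin{equation}\label{eq:graph}
F=y-f(x).
\end{equation}
Here $\phi=(x,y)$, the first coordinate of $x\in{}^*\R^{N-1}$ is $1$, and the linear form $f$ depends on the right vertex. The right label has been divided by one of its coordinates, $\ell_0(\psi)$.

Fix a basis. By induction on dimension, call a real subspace $S$ \emph{heavy} if with positive probability $\bar\psi$ lies in $S$ and in no heavy subspace of smaller dimension. There are countably many heavy subspaces. The \emph{real set} of the basis consists of the edges with $\bar\psi$ outside all proper heavy subspaces. On it, every hyperplane has probability zero.

\begin{lemma}\label{lem:real}
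Let $F$ be minimal on at least one side. Almost every edge outside the real set lies in a rectangle throughout which $|F|\ll|\phi||\psi|$. Up to a null set, $\bar\phi$ and $\bar\psi$ define the same real set.
\end{lemma}
\begin{proof}
Consider the edges with $\bar\psi$ in a proper heavy subspace $S$ and in no smaller one. If $\bar\phi\not\perp S$ on a subgraph of them, project both labels orthogonally to $S$. By Lemma~\ref{lem:wild}, this gives a wild labeling of smaller rank, which is impossible. So $\bar\phi\in S^\perp$ almost everywhere on these edges. Their subgraphs span the required rectangles. These edges also lie, up to a null set, outside the real set defined by $\bar\phi$. The converse is symmetric.
\end{proof}

The next lemma says that continuous variation of a label cannot be hidden at a scale that the labeling never sees.

\begin{lemma}\label{lem:vis}
Let $F$ be right-minimal, and let $\rho$ be a ratio of two nonzero linear forms in $\psi$.

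{\rm(a)} If all real sets are null, almost every edge has a constant $c$ with $|\rho-c|\ll|\rho|$.

{\rm(b)} In any case, almost every edge has a constant $c$ with $|\rho|\asymp c$.
\end{lemma}
\begin{proof}
On a real set, every nonzero linear form is almost everywhere comparable to a constant times $|\psi|$. So (b) follows from (a) by exhausting the real sets. For (a), we may assume that $\rho$ is not constant and is one of the coefficients of $f$ in \eqref{eq:graph}. Write $F(p,g)=y-g(x)$.

\emph{Improving a fixed approximation.} Fix a form $g_0$. We show that almost every edge lies in a rectangle throughout which $|F(p,g)|\ll|F(p,g_0)|$. Both terms of
\[
F=F(p,g_0)+(g_0-f)(x)
\]
are tame. By Lemma~\ref{lem:sum}, a majorant attained by the second has $b\asymp|F(p,g_0)|/a(p)$ at the edge. By Lemma~\ref{lem:line}, both sides are comparable to one constant. Shrink the rectangle so that these two comparisons hold throughout, with a fixed finite factor. Then $|F(p,g)|\lesssim|F(p,g_0)|$ on it. In some basis, therefore, $|\phi|\lesssim|F(p,g_0)|$ and $|\psi|\lesssim1$ on it. Now apply Lemma~\ref{lem:real}.

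\emph{Removing the coefficient $\rho$.} For each right vertex, consider a finite set of candidate forms whose $\rho$-coefficient is $1$. It consists of the coordinate form and all $(f-g)/(\rho(f)-\rho(g))$, where $g$ ranges over the forms of right vertices with $\rho(g)\ne\rho(f)$. Let $x$ come from a random neighbor of the vertex. Consider the symmetric zero-sum game in which the candidate with smaller $|h(x)|$ wins. The minimax theorem gives a rational distribution on candidates $h$ such that
\begin{equation}\label{eq:game}
\Pr_{h,x}\bigl[|h'(x)|<|h(x)|\bigr]\le1/2\quad\text{for every candidate }h'.
\end{equation}
Realize these distributions by a blow-up of the right side. There we have
\[
F=\bigl(y-(f-\rho h)(x)\bigr)-\rho h(x).
\]
Each term omits a coordinate of $\phi$, so both are tame. Lemma~\ref{lem:sum} gives a majorant of $F$ with $ab\lesssim|\rho h(x)|$ at almost every edge. Choose right vertices at the quantiles of $b$ in this majorant. Almost every edge then has a form $g_0$ whose value of $b$ is no larger than its own, and so $|F(p,g_0)|\lesssim|\rho h(x)|$.

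Together with the first part, this gives countably many rectangles $A_i\times B_i$ of the original graph with the following property. For almost every edge and choice of $h$, some rectangle contains the edge and has $|(f-g)(x)|\ll|\rho h(x)|$ for every $g$ from $B_i$.

Partition the right vertices by membership in $B_1,\dots,B_r$. Choose a representative in each part, and let $g$ be the form of the representative of $f$'s part. The last inequality then fails with probability $z_r$, where $z_r\to0$. Fix a real $\eps>0$. If $|\rho(f)-\rho(g)|\ge\eps|\rho(f)|$, then \eqref{eq:game} shows that $|(f-g)(x)|<\eps|\rho h(x)|$ has conditional probability at most $1/2$. Such vertices therefore carry mass at most $2z_r$. Let $\eps\to0$, and then $r\to\infty$.
\end{proof}

Say that $\phi$ has \emph{countably many magnitudes} if conclusion (b) holds for all ratios of nonzero linear forms in $\phi$. This is true when $F$ is left-minimal, and on any subgraph of a real set.

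\begin{lemma}\label{lem:flat}
Let $F$ be right-minimal and in graph form, and let $\phi$ have countably many magnitudes. For every real $\eta>0$ and finite $J$, the pair $(x,f)$ of a random edge has an $\eta$-flat hierarchy of depth $J$. Its cells are faces of finitely many linear forms, restricted to the hyperplane where the first coordinate is $1$.
\end{lemma}
\begin{proof}
It suffices to construct one level. We then repeat inside every cell of positive measure and take the common refinement.

Apply Lemma~\ref{lem:cut}, with parameter $1/r$ for an infinite $r$, to the vectors $x$ of the edges. For each right vertex choose a form $h$ maximizing the fraction of its neighbors whose face is not $\eta$-flat for $h$. The labeling $h(x)$ is tame. So almost every edge satisfies one of two alternatives. Either $x$ lies in a fixed subspace on which $h$ vanishes, or $|h(x)|\gtrsim|h||x|$ in a fixed basis.

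In the second case, $|x|$ is comparable to one of countably many constants. Hence $x$ lies in one of countably many small cubes that is $\eta$-flat for $h$. In both cases we have a fixed polyhedron that contains $x$ and is flat for $h$. The faces crossed by its defining forms have measure zero, so it almost surely contains the face of $x$.

The left side of \eqref{eq:flat} is therefore infinitesimal for every infinite $r$. By underspill, it is at most $\eta$ for some finite $r$.
\end{proof}

\section{Large Bicliques in Critical Graphs: The Third Step}\label{sec:three}

Put $e=d-1$ and $\omega_k=\sum_i\max(0,k-\delta_i)$. Call $\theta\in(0,1)^2$ \emph{admissible} if, for some integer $k\ge1$,
\begin{equation}\label{eq:adm}
(e+k)\theta_1+\omega_k\theta_2>e+\omega_k .
\end{equation}
This is an open condition, and it implies $\theta_1+\theta_2>1$. The goal of this section is the following statement about finite graphs, which does not use $d\le s$. For complete graphs it is essentially the density theorem of Alon et al.~\cite{APPRS}.

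\begin{theorem}\label{thm:dense}
For every admissible $\theta$ there is a constant $C$ with the following property. Assign points of $\R^d$ to the left vertices of a $\theta$-critical graph, and points of $\R^s$ to its right vertices. Then there are sets $A\subseteq\R^d$ and $B\subseteq\R^s$, each defined by at most $C$ sign conditions of degree at most $\Delta$, such that $A\times B$ contains at least a $1/C$ fraction of the edges and every polynomial of $\Phi$ has constant sign on $A\times B$.
\end{theorem}

Say that $\phi$ has \emph{dimension at most $d$} if, for some finite $D$, any $d+2$ linear forms in $\phi$ satisfy a nonzero homogeneous polynomial relation of degree $D$. Linear images inherit this property. By counting coefficients, it holds for labels taken from a fixed semi-algebraic set of dimension at most $d$. It suffices to prove:
\begin{quote}
$(*)$\quad On a spread graph with admissible $\theta$, every labeling whose left label has dimension at most $d$ is tame.
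\end{quote}
Indeed, take an ultraproduct of counterexamples to the theorem with $C\to\infty$. Each polynomial of $\Phi$ is a labeling in which $\phi(p)$ is the vector of monomials of $p$. By $(*)$, almost every edge either lies in a product of orthogonal subspaces, or has $|F|\gtrsim|\phi||\psi|>0$ in some basis. In the second case it lies in a product of two narrow polyhedral cones on which the sign is constant. Intersect these rectangles over the polynomials of $\Phi$. One of the countably many intersections has positive measure, contradicting the choice of the counterexamples.

\subsection{A minimal counterexample}

Suppose $(*)$ fails. Let $N_1$ be the least rank of a wild labeling with left label of dimension at most $d$, over all admissible $\theta$ and all spread graphs. A \emph{chain} is a sequence $F_1,\dots,F_{N_1}$ of wild labelings of one such graph, satisfying these conditions:
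\begin{itemize}
\item the left label of $F_1$ has dimension at most $d$;
\item for odd $i$, the right label of $F_{i+1}$ is a linear image of that of $F_i$;
\item for even $i$, the left label of $F_{i+1}$ is a linear image of that of $F_i$.
\end{itemize}
Any initial segment extends to a chain by repetition. Consider only chains whose rank sequence is lexicographically least, again over all admissible $\theta$ and all spread graphs.

In such a chain, $F_i$ is right-minimal for odd $i$ and left-minimal for even $i$. Otherwise we could replace it by a labeling of smaller rank on a subgraph of a blow-up. The ranks are nonincreasing and at least $2$, so some $F_i,F_{i+1}$ have equal rank. This $F_i$ is minimal on both sides, since otherwise we could replace $F_{i+1}$.

Suppose $F_{i+1}$ has a real set of positive measure, for any $i$. On the side that it shares with $F_i$, some ratio of coordinates has a non-atomic standard part on that set. By Lemma~\ref{lem:vis}(a) or its mirror image,
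\begin{equation}\label{eq:down}
F_{i+1}\text{ has a real set of positive measure}\ \Longrightarrow\ F_i\text{ has one}.
\end{equation}

\subsection{Trees of critical subgraphs}

Fix a $\theta$-spread graph with a least chain, and a member $F$ of the chain whose position makes it right-minimal. Let $N$ be its rank. Delete a null set and put $F$ in graph form. Choose $\gamma>0$ so that $\theta'=\theta/(1+\gamma)$ is admissible. A \emph{critical tree} is a refining sequence of partitions of an edge set, the \emph{root}, into \emph{nodes}, such that:
\begin{description}
\item[(T1)] every node is $\theta'$-critical;
\item[(T2)] in every seminorm, the diameter of the set of forms $f$ in a child is at most half of that in its parent;
\item[(T3)] for every linear form in $\phi$ or in $\psi$, the children that it crosses contain at most half of the parent's edges.
\end{description}
Condition (T2) concerns the vectors $\psi/\ell_0(\psi)$, so it depends on the basis only through $\ell_0$. By (T3), for any fixed polyhedron, almost every edge whose label lies in it belongs to a node of finite level whose labels all lie in it.

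Any finite partition of our graph can be refined to a forest of critical trees, as follows. To split a node, cover its forms by $O(1)$ small translates of the John ellipsoid of their convex hull, which gives (T2). Refine by Lemma~\ref{lem:cut} on both sides, which gives (T3). From each of the resulting $O(1)$ edge groups, repeatedly remove a subset of maximum $\theta'$-value, which gives (T1). The roots are obtained from the initial partition by the same greedy removal.

A subset removed while at least a $z$ fraction of the parent's edges remains in its group has at least $z$ times the parent's value. Only an $O(z)$ fraction of the edges is removed later. So the expected logarithm of the value drops by $O(1)$ per level. On the other hand, $\theta$-spreadness gives
$\val_{\theta'}(E')\lesssim\val_{\theta'}(E)(|E'|/|E|)^{\gamma/(1+\gamma)}$
for all $E'\subseteq E$. Thus the level-$l$ node $E_l$ of a random edge satisfies
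\begin{equation}\label{eq:ent}
\E\log(|E|/|E_l|)\le C_1l+C_2 .
\end{equation}
Here $C_2$ is finite and $C_1$ depends only on $N,\theta,\theta'$.

Let $\K$ be the class of all critical trees whose root carries a least chain, and in which the chain is wild on the node of almost every edge at every finite level. We keep $\theta'$, the degree $D$, and the position of $F$ fixed. This class is defined by countably many internal conditions, so saturation applies to it. Almost every subtree of a member is a member. By \eqref{eq:ent}, almost every edge of the forest above lies in nodes of positive measure at all finite levels, and hence in a tree of $\K$.

Given a nonzero seminorm, let $D_l$ be the diameter of the forms in the level-$l$ node of a random edge. It is almost surely positive, by minimality. Call a tree \emph{$\lambda$-slow} if, for some nonzero seminorm, the event
\begin{equation}\label{eq:slow}
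D_l\ge2^{-\lambda l}D_0\quad\text{for all finite }l
\end{equation}
has positive measure. Let $\lambda^*\in[1,\infty]$ be the infimum of the real $\lambda$ for which $\K$ contains a $\lambda$-slow tree.

For a random edge $(p,\sigma)$, its \emph{level-$l$ partner} is the form of a uniformly random neighbor of $p$ in the same level-$l$ node. It is exchangeable with $f$ given $p$ and the node.

\begin{lemma}\label{lem:partner}
Let $0<\lambda<\lambda^*$ and $\eps>0$. There is a finite $K_1$ such that the following holds for every sufficiently large finite $K$, with $M=\lfloor\lambda K\rfloor$, for every tree in $\K$, and for every finite $i\ge1$. Let $g_i$ be the level-$iK$ partner and $h_i=f-g_i$. Let $\|h\|=\max_a|h(x_a)|$, where the $x_a$ have first coordinate $1$ and may depend on the node of level $(i-1)K$. Then, with probability at least $1-\eps$,
\begin{equation}\label{eq:sep}
0<D_{iK+K_1}\le\|h_i\|\le2^{-M}D_{(i-1)K+K_1},
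\qquad|h_i(x)|\le\|h_i\|/4 .
\end{equation}
\end{lemma}
\begin{proof}
\emph{The lower bound.} Let $g$ be a level-$0$ partner, and fix a nonzero vector $v$. Lemma~\ref{lem:line} gives a constant $c$ between $f(v)$ and $g(v)$. By Lemma~\ref{lem:vis}(b), $f(v)$ lies in one of countably many intervals of length at most $|f(v)-c|$. By (T3), all the values in some node of finite level lie in that interval. Every seminorm is equivalent to the maximum of $N$ evaluations, so (T2) shows that almost surely $D_l\le\|f-g\|$ for some finite $l$.

For any prescribed failure probability, one level $K_1$ works for all trees and seminorms. Otherwise saturation would give a single tree and seminorm for which every finite level fails. Apply this to the subtrees at level $iK$.

\emph{The upper bound.} Take $\lambda<\lambda_1<\lambda^*$ and $\eps'>0$. By saturation there is a finite $K_0$ such that, for all trees and nonzero seminorms, with probability at least $1-\eps'$ some $l\le K_0$ has $D_l<2^{-\lambda_1l}D_0$. Following the covering argument of~\cite{KW}, walk down the levels, taking such a jump when one is available and a single step otherwise. Over $K'$ levels the logarithm of the diameter drops by at least $\lambda_1(K'-K_0-X)$. Here $X$ counts the levels with no available jump, so $\E X\le\eps'K'$. Take $\eps'$ small and $K'=K-K_1$ large. Markov's inequality and $\|h_i\|\le D_{iK}$ give the bound.

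\emph{The value at $x$.} In a node of level $iK+K_1$, let $c$ be the value at $x_1$ of one of its forms, and write
\[
F=\bigl(y-c-f(x-x_1)\bigr)+\bigl(c-f(x_1)\bigr).
\]
The terms have ranks $N-1$ and $1$, so they are tame. Lemma~\ref{lem:sum} gives $|F|\ll D_{iK+K_1}\le\|h_i\|$. The same holds, with the same probability, for the partner's edge. Finally, $|h_i(x)|$ is at most the sum of these two values of $|F|$.
\end{proof}

The indices satisfying \eqref{eq:sep} satisfy (S1) and (S2).

\begin{lemma}\label{lem:finite}
If $\phi$ has countably many magnitudes on the original graph, then $\lambda^*<\infty$. Moreover, in any slow tree of $\K$, the event \eqref{eq:slow} meets a real set of $F$ in positive measure.
\end{lemma}
\begin{proof}
Suppose $\lambda^*=\infty$. Fix a small $\eps$ and take $w$ from Lemma~\ref{lem:key}. Choose $\lambda>100wC_1/\eps$, and take $K,M$ from Lemma~\ref{lem:partner} with error $\eps/4$. Lemma~\ref{lem:flat} supplies the hierarchy that Lemma~\ref{lem:key} requires. Build a forest starting from the partition by $(Z,\tau)$. Partners then preserve $Z$, and every gauge is constant on each tree.

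Take $q$ large but finite, and put $H=5C_1qK/\eps$. By \eqref{eq:ent}, the node of level $(q+1)K$ holds at least a $2^{-H}$ fraction of the edges with probability at least $1-\eps/4$. Under \eqref{eq:sep}, the ball in (S3) contains all the forms of this node. So the partners are $(M,H)$-separated. By transfer, Lemma~\ref{lem:key}(a) gives $qM\le8w(H+1)$, contradicting the choice of $\lambda$.

For the second claim, suppose that all real sets are null on a subgraph of the event \eqref{eq:slow}. Its seminorm is equivalent to the maximum of evaluations at $N$ vectors $v_a$. Apply Lemma~\ref{lem:vis}(a) to each $(f-f_0)(v_a)$, for a fixed form $f_0$ of the root. Almost every edge of the subgraph then has $f$ in a fixed polyhedron of diameter $\ll D_0$. By (T3), $D_l\ll D_0$ at some finite level, contradicting \eqref{eq:slow}.
\end{proof}

\subsection{Thin slabs have small mass}

Apply Lemma~\ref{lem:finite} to a member of the chain that is minimal on both sides. By \eqref{eq:down}, we obtain a least chain in which $F_1$ has a real set of positive measure. Restrict to a subgraph of that set. Now repeat the previous subsection with $F=F_1$, decreasing the admissible exponents once more. Lemma~\ref{lem:finite} applies again, so the new class has $\lambda^*<\infty$. We write $\theta$ for its exponents.

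Fix a small $\eps>0$, and choose $\lambda<\lambda^*<\lambda'$ with $\lambda/\lambda'>1-\eps/2$. Take a $\lambda'$-slow tree. Let $E'$ be an intersection, of positive measure, of its event \eqref{eq:slow} with a real set. After an orthogonal change of the basis of that real set, a multiple of $\ell_0$ is a coordinate. Use the graph form in this basis.

By Lemma~\ref{lem:real}, $x,y,f$ are finite almost everywhere on $E'$. Their standard parts satisfy $y=f(x)$, and neither standard label gives positive mass to a hyperplane. The standard parts of differences of forms from $E'$ span, so the seminorm in \eqref{eq:slow} is $\lesssim D_0|\cdot|$. Hence, on $E'$, the level-$l$ node has Euclidean diameter at least $c2^{-\lambda'l}$, for a real $c>0$.

From now on we condition on $E'$ and let $x,y,f$ denote the standard parts. We verify the hypotheses of Lemma~\ref{lem:key}(b). Take a large $K$, and $M$, from Lemma~\ref{lem:partner} with error $\eps\pi(E')/4$. Apply Lemma~\ref{lem:flat}, with a smaller $\eta$, to a subgraph filling almost all of $E'$, and take standard parts of the normalized defining forms. This gives the required flat hierarchy for the real pair $(x,f)$. After discarding null cells, its cells are open in the affine chart. So all valid gauges are equivalent to the Euclidean norm, with constants independent of $q$.

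By (T3), the set $E'$ and the real labels are measurable, up to null sets, with respect to the nodes of finite level. Thus, with probability tending to $1$ as $i\to\infty$:
\begin{itemize}
\item $(Z,\tau)$ agrees with a function of the node of level $(i-1)K$;
\item the edge of the level-$iK$ partner is in $E'$ and has the same class $Z$;
\item $\|h_i\|\le1$ for every gauge.
\end{itemize}
When the second property fails, replace $g_i$ by $f$; this preserves exchangeability. Let $U$ consist of the indices for which these properties, \eqref{eq:sep}, and (S3) hold, and let it be empty if the gauge is invalid. For $i\in U$ we have $\|h_i\|\ge2^{-T}$, where $T=\lceil\lambda'(q+1)K\rceil+O(1)$.

Put $H=NT$. Since $f$ has only $N-1$ coordinates, the grid cubes of side comparable to $2^{-T}$ and mass below $2^{-H}$ have total mass $o(1)$ in any bounded set. So (S3) fails with probability $o(1)$. For large $q$, all the hypotheses hold, and $qM\ge(1-\eps)T$.

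Let $\nu'$ be the law of $f$. We conclude that for arbitrarily large $T$ there are a cell $\tau$ and a set $B$ such that
\begin{equation}\label{eq:slab}
\Pr[x\in\tau,\ f\in B]\ge c_0,\qquad
\nu'\{f\in B:|y'-f(x')|\le2^{-T}\}\le2^{-(1-O(\eps))T}
\end{equation}
for all $x'\in\tau$ and $y'\in\R$. The constant $c_0>0$ does not depend on $T$, because $(Z,\tau)$ has finitely many values.

\subsection{Putting it all together}

Take standard parts of the normalized polynomial relations for $\phi$. They show that $(x,y)$ lies in a real semi-algebraic set of dimension at most $d$. Split that set into images of open cubes under smooth semi-algebraic embeddings $\chi$~\cite{BCR}. The zero-dimensional pieces are null. Write $(x,y)=\chi(u)$ with $u=(u_1,u')$, where $u'$ has at most $e$ coordinates.

We have $\partial F/\partial u_1\ne0$ almost everywhere. Otherwise the right label annihilates the nonzero vector $\partial\chi/\partial u_1$ on a set of positive measure. This vector has first coordinate $0$ and ranges over a semi-algebraic set of dimension at most $d$. Lift it to an internal left label with values in the extension of that set. By Lemma~\ref{lem:wild}, we obtain a wild labeling of rank $N_1-1$ on a subgraph, contradicting the choice of $N_1$.

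The implicit function theorem now covers almost all edges by countably many compact boxes in $(u,f)$-space. In each, the edges satisfy $u_1=\Psi(u',f)$ for a smooth $\Psi$, and all pairs satisfy $|F|=O(|u_1-\Psi(u',f)|)$. Finitely many boxes cover all but $c_0/4$ of the mass; restrict to the one holding most of the event in \eqref{eq:slab}.

Push $\mu$ and $\nu$ forward to the real labels. By \eqref{eq:spread}, $\nu'$ is absolutely continuous with respect to $\nu$. Remove from $B$ the forms with $d\nu'/d\nu<c_0/4$. The remaining edges have mass at least some $c_1>0$ independent of $T$. The slab estimate now holds for $\nu$, up to a constant factor.

Let $k$ be as in \eqref{eq:adm}, and let $L=T/k+O(1)$ be an integer. Cut the $u'$-space into cubes of side $2^{-L}$. For each cube and each $f\in B$, take the Taylor polynomial of $\Psi(\cdot,f)$ of degree $k-1$ at the cube's center. Round its coefficients of order $l$ to multiples of $2^{-(k-l)L}$. The result approximates $\Psi$ within $O(2^{-kL})$ on the cube.

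For each cube and each rounded polynomial, form a rectangle $A_i\times B_i$. The set $B_i$ consists of the forms giving that polynomial. The set $A_i$ consists of the points over the cube that have $x\in\tau$ and lie within the approximation error of its graph. These rectangles cover the remaining edges.

A form lies in $O(2^{eL})$ of the sets $B_i$. A point lies in $O(2^{(\omega_k-k)L})$ of the sets $A_i$: there are that many choices of the nonconstant coefficients, and then $O(1)$ choices of the constant one. The rectangles are disjoint, and for a suitable $L$ they lie in $\{|F|\le2^{-T}\}$. Therefore
\[
\sum_i\mu(A_i)=O(2^{(\omega_k-k)L}),\quad
\sum_i\nu(B_i)=O(2^{eL}),\quad
\sum_i\mu(A_i)\nu(B_i)=O(2^{-(1-O(\eps))kL}).
\]
By \eqref{eq:spread} and H\"older's inequality,
\begin{align*}
c_1&\le C\Bigl(\sum_i\mu(A_i)\Bigr)^{1-\theta_2}
\Bigl(\sum_i\nu(B_i)\Bigr)^{1-\theta_1}
\Bigl(\sum_i\mu(A_i)\nu(B_i)\Bigr)^{\theta_1+\theta_2-1}\\
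&=O\bigl(2^{(e+\omega_k-(e+k)\theta_1-\omega_k\theta_2+O(k\eps))L}\bigr).
\end{align*}
By \eqref{eq:adm}, the exponent is negative if $\eps$ was chosen small enough. Letting $T\to\infty$ gives a contradiction. This proves $(*)$ and Theorem~\ref{thm:dense}. \qed

\section{Computing the Partition: The Final Step}\label{sec:alg}

All objects are now finite. Put $\theta^{(j)}=(j/\kappa_j,1-1/\kappa_j)$, and consider the polygonal path through
\[
(1,0),\ \theta^{(d)},\ \dots,\ \theta^{(s)},\ (0,1).
\]
By the definition of $\omega_k$, we have $kj-\omega_k\le\delta_1+\dots+\delta_j$, with equality when $\delta_j\le k\le\delta_{j+1}$. So all vertices of the path lie on or below each line $(e+k)\theta_1+\omega_k\theta_2=e+\omega_k$. The first segment lies on the line with $k=1$, and the segment $\theta^{(j)}\theta^{(j+1)}$ lies on the line with $k=\delta_{j+1}$. The last segment lies on $\theta_1+s\theta_2=s$, which also has all vertices on or below it. This is the line with $k=1$ when points and ranges exchange roles.

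Fix a small $\eps>0$ and translate the path by $(3\eps,3\eps)$. Let $\Theta$ be its convex hull; the translated path is the upper boundary of $\Theta$. By compactness there is a finite list of exponents $\theta'$, each admissible for one of the two roles, such that every $\theta$ on this boundary has a listed $\theta'\le\theta-(\eps,\eps)$. Let $C$ be a constant for which Theorem~\ref{thm:dense} holds for the whole list.

\subsection{Algorithm}

Let $\eta$ be a small constant. If $m$ or $n$ is below a large constant $n_0$, output single-edge bicliques. Otherwise proceed as follows.

\begin{description}
\item[(i)] Apply Lemma~\ref{lem:cut} to the vectors of monomials of degree at most $\Delta$ of the points, and separately to those of the ranges. Let $t=\eta^{-O(1)}$ bound the number of faces, and put $r=\lceil t/\eta\rceil$.

\item[(ii)] Order each side by face and then lexicographically. Use selection to cut it into $r$ consecutive, nearly equal \emph{groups}. The \emph{cell} of a group is the preimage of its face, or the whole space if the group meets several faces. Any polynomial of degree at most $\Delta$ crosses the cells of at most $3\eta r$ groups.

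\item[(iii)] A pair of groups is \emph{resolved} if all polynomials of $\Phi$ have constant sign on the product of the two cells. This is a test of constant size. Output the resolved pairs on which $\Phi$ holds.

\item[(iv)] The unresolved pairs form a graph on the groups. For a listed $\theta'$ specified below, repeatedly remove from it a subset $E'$ of maximum $\theta'$-value, found by exhaustive search. For each $E'$, recurse on the points and ranges in the groups incident to it.
\end{description}
Apart from the recursive calls, this takes $O(m+n)$ time. The output is a biclique cover, which we make disjoint below.

\subsection{Analysis}

Each $E'$ is $\theta'$-critical. Apply Theorem~\ref{thm:dense} to it, with one representative from each group. An unresolved pair whose representatives lie in $A\times B$ must have a cell crossed by a polynomial defining $A$ or $B$. Hence, on one side, at most $3C\eta r$ groups carry a $1/(2C)$ fraction of $E'$. Put $\mu'=m(E')/r$ and $\nu'=n(E')/r$. Criticality then gives $\min(\mu',\nu')=O(\eta)$.

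If $z$ edges remain when $E'$ is removed, maximality of its value gives $(\mu')^{\theta_1'}(\nu')^{\theta_2'}\le|E'|/z$. These ratios sum to $O(\log r)$. So, for $\theta\ge\theta'+(\eps,\eps)$,
\begin{equation}\label{eq:contract}
\sum_{E'}(\mu')^{\theta_1}(\nu')^{\theta_2}=O(\eta^\eps\log(1/\eta)).
\end{equation}

To allow the exponents to vary between subproblems, put $\Lambda=\log^2(2r)$ and define
\[
\log V(m,n)=\max_{\theta\in\Theta}\bigl(\theta_1\log m+\theta_2\log n-\Lambda|\theta|^2\bigr).
\]
Up to constant factors, $V(m,n)$ equals $(mn)^{3\eps}W(m,n)$. For $m,n\ge n_0$ the maximizer $\theta$ lies on the upper boundary. We use its listed $\theta'$ in step (iv); it suffices to use logarithms rounded to integers.

By strong concavity, changing $(\log m,\log n)$ by a vector $v$ increases $\log V$ by at most $\theta\cdot v+|v|^2/(4\Lambda)$. A child has sizes $m',n'$ within a factor $2$ of $\mu'm,\nu'n$, and $\mu',\nu'\ge1/r$. So the quadratic term is at most $1/2$, and \eqref{eq:contract} gives
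\[
\sum_{\text{children}}V(m',n')\le O(\eta^\eps\log(1/\eta))\,V(m,n)\le\tfrac12V(m,n)
\]
for small $\eta$. Since $m+n=O(V(m,n))$, the total time and output size are $O(V(m,n))$. Each child has at most half the points or half the ranges, so the depth is $O(\log(2mn))$.

It remains to remove overlaps. Give each point--range pair a unique route down the recursion. It stops at a leaf, or when its pair of groups is resolved. Otherwise it continues to the unique child whose set $E'$ contains that pair of groups.

The \emph{history} of a point or range at a call is the list of its groups at all ancestor calls. It is determined by the signs of $O(\log(2mn))$ polynomials of constant degree. Each call therefore has only polylogarithmically many histories. Whether a pair's route reaches the call depends only on its two histories.

Split every output biclique by history on both sides, and keep the parts whose route reaches the call that produced it. Every containment pair now appears exactly once. The size and time grow by a polylogarithmic factor. As $\eps$ was arbitrary, this proves Theorem~\ref{thm:main}. \qed

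\section{A Matching Lower Bound}\label{sec:lower}

We use random points and random slabs, in the manner of~\cite{Ch89,AC}. Fix $d\le j\le s$ and put $\beta=\kappa_j-j$. Gressman~\cite{Gr} proved that Oberlin's affine curvature condition is attained with its optimal exponent by polynomial submanifolds of every dimension and codimension. In our notation, his result gives a polynomial map $\gamma:[0,1]^e\to\{1\}\times\R^{j-1}$ such that, for every compact convex set $K$ in that hyperplane,
\begin{equation}\label{eq:ob}
\operatorname{vol}_e\gamma^{-1}(K)=O\bigl((\operatorname{vol}_{j-1}K)^{1/\beta}\bigr).
\end{equation}

Put $k=(m^j/n)^{1/\kappa_j}$, so that the $j$th term of $W$ is $nk$. The bound $\Omega(m+n)$ is trivial, so assume $k\ge1$. Put $Y=m/k\ge1$; then $n=Y^jk^{-\beta}$. Choose $m$ independent uniform points $(u,y)$ in $[0,1]^e\times[-CY,CY]$, for a large constant $C$. Choose $n$ ranges
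\[
|y-\langle c,\gamma(u)\rangle|\le1
\]
with independent uniform $c\in[0,Y]^j$. The number of points in each range is binomial with mean $k/C$. So there are $\Omega(nk)$ containments with probability bounded away from zero.

Consider $j$ of the points, and let $v=|\det(\gamma(u_1),\dots,\gamma(u_j))|$, which is almost surely positive. If $v\ge k^{-\beta}$, the expected number of ranges containing them all is at most $2^jn/(vY^j)=O(1)$.

If $v<k^{-\beta}$, let $K=\{\sum a_i\gamma(u_i):|a_i|\le1,\ \sum a_i=1\}$, which has volume $O(v)$. By \eqref{eq:ob}, the expected number of other points that lie in a given range and have $\gamma(u)\in K$ is $O(mv^{1/\beta}/Y)=O(1)$.

By Chernoff's bound and a union bound over tuples and ranges, all these counts are $O(\log(2mn))$, with probability as close to $1$ as we wish. In a biclique with at least $j$ points, choose the tuple maximizing $v$. By Cramer's rule, all points of the biclique have $\gamma(u)\in K$. So every biclique has a side of size $O(\log(2mn))$, and every cover has size $\Omega(nk/\log(2mn))$. Choosing the largest term of $W$ proves Theorem~\ref{thm:lower}. \qed

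\section{Conclusion}

Theorems~\ref{thm:main} and~\ref{thm:lower} settle the exponents of biclique partitions and covers of semi-algebraic graphs, for all dimensions and all sizes of the two sides. The lower bound concerns these representations; it does not restrict algorithms that work in other ways.

Two questions are not addressed here. Our proof uses compactness and gives no explicit dependence on $\eps$, so it does not show whether the subpolynomial factor can be made polylogarithmic. Also, the construction needs the ranges in advance. It is natural to ask for an on-line structure, in every dimension, with $O^*(W(m,n))$ preprocessing time and $O^*(W(m,n)/n)$ query time.

\end{document}
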